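\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newcommand{\mr}{\mathbb R}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mh}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The spectral large sieve on hyperbolic manifolds]{The spectral large sieve on hyperbolic manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the order of magnitude of the best constant in the spectral large sieve inequality for every non-uniform lattice acting on real hyperbolic $n$-space, and for every spectral window of length at least one. When $n \geq 3$, this constant can exceed the size of the family plus the length of the sum by a power.
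\end{abstract}
\maketitle

\section{Introduction}
As an automorphic form $u$ runs through a family $\cF$, its Fourier coefficients $\rho_u(\xi)$ at different frequencies $\xi$ tend to be nearly orthogonal. The most useful measure of this tendency is the smallest $\cD$ for which
\begin{equation*}
\sum_{u \in \cF} \Big| \sum_{\xi} a_\xi \rho_u(\xi) \Big|^2 \leq \cD \sum_\xi |a_\xi|^2
\end{equation*}
holds for all sequences $a_\xi$ supported on a given finite set. If the coefficients have mean square about one, then $\cD$ is at least of the order of the size of the family plus the number of terms, and the large sieve is called optimal when this is the truth.

For the modular surface the large sieve is essentially optimal. This is due to Iwaniec \cite{IwaniecLS}. It was extended to Hecke congruence groups by Deshouillers and Iwaniec \cite{DI}, and to short spectral windows by Jutila \cite{Jutila}. With $N$ terms and a window of length $\Delta$ at height $T$, Jutila's bound is $(T\Delta + N)(TN)^{\varepsilon}$.

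In dimension three, Watt \cite{Watt} treated the Hecke congruence subgroups of $SL_2(\mz[i])$. For Maass forms with spectral parameter at most $T$ and frequencies of absolute value at most $N$, his bound at level one is $T^3 + T^{3/2} N^{2+\varepsilon}$. He asked whether there is a refinement to short windows like that of Jutila. Qi \cite{Qi} lowered the bound to $T^{3+\varepsilon} + T N^{2+\varepsilon}$, and recorded $T^3 + N^{2+\varepsilon}$ as the conjectural one for the cusp forms. These works all rest on Kuznetsov formulas and on estimates for Kloosterman sums. Kuznetsov formulas exist in every dimension \cite{CLPSS} \cite{MW}, but we know of no large sieve inequality for Fourier coefficients in the literature beyond dimension three.

Our purpose is to determine the order of $\cD$ in all dimensions, for arithmetic and non-arithmetic groups alike. We need some notation. Let $n \geq 2$, put $m = n-1$, and let $\mh = \{(x,y) : x \in \mr^m, \, y > 0\}$ be hyperbolic $n$-space. Let $G$ be its group of orientation-preserving isometries, and let $\Gamma \subset G$ be a lattice with a cusp at $\infty$. The translations in the stabilizer $\Gamma_\infty$ form a lattice $\Lambda \subset \mr^m$, which has finite index in $\Gamma_\infty$. We set $\Lambda^* = \{\xi : \xi \cdot \Lambda \subset 2\pi\mz\}$.

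The symbol $\int \cdots du$ will denote the sum over an orthonormal basis of the discrete Laplace spectrum of $\Gamma \backslash \mh$, plus the Plancherel integral over the Eisenstein series. Write the eigenvalue of $u$ as $m^2/4 + t_u^2$, where $t_u \geq 0$ or $it_u > 0$. The Fourier coefficients are defined by
\begin{equation}
\label{eq:Fourier}
u(x,y) = u_0(y) + \frac{y^{m/2}}{|\Gamma(\frac m2 + it_u)|} \sum_{0 \neq \xi \in \Lambda^*} \rho_u(\xi) K_{it_u}(|\xi| y) e^{i \xi \cdot x}.
\end{equation}
For $n = 2, 3$ this gives the usual harmonic weights. For $1 \leq \Delta \leq T$, let $\cD(T,\Delta,N)$ be the least number such that
\begin{equation}
\label{eq:Ddef}
\int_{T - \Delta \leq t_u \leq T} \Big| \sum_{0 < |\xi| \leq N} a_\xi \rho_u(\xi) \Big|^2 du \leq \cD(T,\Delta,N) \sum_{0 < |\xi| \leq N} |a_\xi|^2
\end{equation}
for all complex $a_\xi$. The family in \eqref{eq:Ddef} has size about $\Delta T^{n-1}$, and the sum has about $N^{n-1}$ terms.

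\begin{theorem}
\label{thm:main}
There is an $N_0 = N_0(\Gamma)$ such that for $1 \leq \Delta \leq T$ and $N \geq N_0$,
\begin{equation}
\label{eq:main}
\cD(T,\Delta,N) \asymp_\Gamma \Delta T^{n-1} + \Delta T N^{n-2} + N^{n-1}.
\end{equation}
\end{theorem}

There are no factors $N^{\varepsilon}$ or $\log N$ in either direction. For $n=2$ the first two terms coincide. In higher dimensions the middle term matters, and comparing it with the other two gives
\begin{corollary}
Let $n \geq 3$. The large sieve \eqref{eq:Ddef} is optimal precisely in the ranges $N \ll T$ and $N \gg T\Delta$. When the number of terms is comparable to the size of the family, $\cD(T,\Delta,N)$ exceeds both by a factor of order $\Delta^{(n-2)/(n-1)}$.
\end{corollary}
Other families for which the large sieve is known not to be optimal may be found in \cite{IwaniecLi} and \cite{dFDH}.

The upper bound depends on $\Gamma$ through only two quantities. One is the volume $v$ of $\Gamma_\infty \backslash \mr^m$. To define the other, note that for $\gamma \in \Gamma \setminus \Gamma_\infty$ the height of $\gamma(x,y)$ has the form
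\begin{equation}
\label{eq:height}
y(\gamma(x,y)) = \frac{y}{c_\gamma^2 (|x - x_\gamma|^2 + y^2)}, \qquad x_\gamma = \gamma^{-1} \infty, \quad c_\gamma > 0.
\end{equation}
For $n=2,3$ the number $c_\gamma$ is the absolute value of the lower left entry of $\gamma$. Let $q = \inf_\gamma c_\gamma$, which is positive because $\infty$ is a cusp.

\begin{theorem}
\label{thm:upper}
For $1 \leq \Delta \leq T$ and $N > 0$, we have
\begin{equation}
\cD(T,\Delta,N) \ll \frac{1}{v} \Big( T\Delta + \frac Nq \Big) \Big( T + \frac Nq \Big)^{n-2},
\end{equation}
with an implied constant depending only on $n$.
\end{theorem}

For $n=2$ this is Jutila's inequality, without the $\varepsilon$ and for any cofinite Fuchsian group with a cusp. For $n=3$ it is a refinement of the kind Watt asked for, in the case of Maass forms. It should be pointed out that Qi's theorem also covers non-spherical representations, and so has a second spectral parameter. By enlarging the range of that parameter one can deduce from it the bound $(T^3 + T^2 N + N^2)(TN)^{\varepsilon}$. Thus for the Picard group and $\Delta = T$, Theorem \ref{thm:upper} is implicit in \cite{Qi} up to the $\varepsilon$.

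Remarks. Theorem \ref{thm:upper} applies in particular to the cusp forms alone. The lower bound in Theorem \ref{thm:main} concerns the whole spectrum, since a general lattice is not known to have many cusp forms. We treat only eigenfunctions on $\Gamma \backslash \mh$, and not the non-spherical part of $L^2(\Gamma \backslash G)$.

The proofs use no estimates for Kloosterman sums. The upper bound draws on three familiar ideas. The first is to bound the coefficients of a single form by counting how often a horoball covers the quotient; see \cite[Theorem 3.2]{IwaniecBook}, and \cite{Sodergren} for higher dimensions. The second is Gallagher's proof \cite{Gallagher} of the classical large sieve by a Sobolev inequality. The third is to replace a Maass form by a better vector in the same representation, as in Bernstein--Reznikov \cite{BR} and Venkatesh \cite{Venkatesh}. The use of one Kirillov function for a whole family also occurs in the work of Jana and Nelson \cite{JN}. For the middle term of the lower bound we compute a hyperplane period in two ways. This is a localized form of the functional equations of Maass \cite{Maass}, and the mean square of the period is a sum of the type studied by Zelditch \cite{Zelditch}.

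\section{Heuristic remarks}
This section is informal, and nothing in it is used later. We fix $\Gamma$, suppose that $N \geq T$, and put $C = N/T$.

\subsection{On Theorem \ref{thm:upper}}
By duality, the problem is to bound $\sum_\xi |\int b(u) \rho_u(\xi) du|^2$. Suppose that all the forms in the family had the same Bessel function in \eqref{eq:Fourier}. Parseval's formula would then control this sum by the integral of $|\int b(u) u \, du|^2$ over the region $y \gg 1/C$. That region covers $\Gamma \backslash \mh$ about $C^m$ times, and the resulting bound is $T^m C^m = N^m$.

In reality $K_{it}$ bears little resemblance to $K_{iT}$ once $|t-T|$ is large. However, the representation generated by $u$ contains a vector whose Whittaker function is a truncation of $K_{iT}$. This vector is a function on the unit tangent bundle, and it oscillates in the direction variable with frequency about $|t-T|$. The $C^m$ sheets of the covering correspond to directions that are $1/C$ apart, so summing over them is no worse than integrating as long as $|t - T| \leq C$. We therefore expect the bound $N^m$ to persist for windows of length $C$. A longer window can be cut into $\Delta/C$ such pieces, and this produces the term $\Delta T N^{m-1}$.

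\subsection{The middle term}
Cutting up the window looks wasteful, so let us indicate why it is not. Integrate $u$ over a piece of a vertical hyperplane, of bounded hyperbolic size, at height $1/C$. The result is a linear form in those $\rho_u(\xi)$ for which $\xi$ lies in a tube of length $TC$ and radius $C$, normal to the hyperplane. If the piece lies above a point $x_\gamma$, then $\gamma$ carries it to a piece of a vertical hyperplane at height about $C$. The same integral is therefore also a linear form supported on a tube of length $T/C$ and radius $1/C$.

These two linear forms would have comparable norms if both tubes contained the number of lattice points predicted by their volumes. The second tube has volume $T/C^m$, yet it contains about $T/C$ lattice points when its axis is rational. The short linear form has the mean square predicted by the diagonal terms. Hence the long one has a mean square that is too large by a factor $C^{m-1}$, and $\Delta T^m C^{m-1}$ is the middle term of \eqref{eq:main}.

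\section{Preliminary results}
\label{section:prelim}
Until the end of Section \ref{section:vector}, implied constants do not depend on $\Gamma$ unless this is indicated. For a measurable part $\cF$ of the spectrum, $\cD_\cF(N)$ denotes the best constant in \eqref{eq:Ddef} when the integral is taken over $\cF$.

Let $\bn(x), \ba(y) \in G$ be the translation by $x$ and the dilation by $y$. The stabilizer of $(0,1)$ is a copy of $SO(n)$. It contains the group $SO(m)$ of rotations about the vertical axis, and $G/SO(m)$ is the unit tangent bundle of $\mh$. The Haar measure on $G$ is normalized so that $L^2(\Gamma \backslash \mh)$ embeds isometrically in $L^2(\Gamma \backslash G)$. Fix a basis of the Lie algebra $\mathfrak g$ of $G$ containing a basis of $\mathfrak{so}(n)$. For a smooth vector $\psi$ in a unitary representation, write
\begin{equation*}
\|\psi\|_{l} = \max \| Z_1 \cdots Z_l \psi \|,
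\end{equation*}
where the $Z_i$ run over the basis of $\mathfrak{so}(n)$.

Our first lemma is the only point at which the geometry of $\Gamma$ enters the upper bound.
\begin{lemma}
\label{lemma:sampling}
Let $\Psi$ be a smooth vector in $L^2(\Gamma \backslash G)$ that is right invariant under $SO(m)$. Let $Y > 0$ and $B = 1 + (qY)^{-1}$. Then
\begin{equation}
\label{eq:sampling}
\int_Y^\infty \int_{\Gamma_\infty \backslash \mr^m} |\Psi(\bn(x) \ba(y))|^2 \frac{dx \, dy}{y^{m+1}} \ll B^m \sum_{l=0}^{m} B^{-2l} \|\Psi\|_l^2.
\end{equation}
\end{lemma}
\begin{proof}
Regard $\Psi$ as a function $\Psi(p,\omega)$ of a point $p \in \mh$ and a unit tangent vector $\omega$ at $p$. Let $\omega_\gamma(p)$ be the vector pointing towards $\gamma^{-1}\infty$. The left side of \eqref{eq:sampling} equals
\begin{equation*}
\int_{\Gamma \backslash \mh} \sum_{\substack{\gamma \in \Gamma_\infty \backslash \Gamma \\ y(\gamma p) \geq Y}} |\Psi(p, \omega_\gamma(p))|^2 dp.
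\end{equation*}
The angle $\theta$ at $(x,y)$ between the geodesic rays to $\infty$ and to $x_\gamma$ satisfies $\sin^2(\theta/2) = y^2/(|x-x_\gamma|^2 + y^2)$. Apply this at the point $\gamma_1 p$, with $\gamma = \gamma_2 \gamma_1^{-1}$. By \eqref{eq:height}, the angle $\theta$ between $\omega_{\gamma_1}(p)$ and $\omega_{\gamma_2}(p)$, for two distinct cosets in the sum, satisfies
\begin{equation*}
\sin^2(\theta/2) = c_{\gamma}^2 \, y(\gamma_1 p) \, y(\gamma_2 p) \geq q^2 Y^2.
\end{equation*}
Hence the open spherical caps of radius $1/B$ around the vectors $\omega_\gamma(p)$ are disjoint. The Sobolev inequality on such a cap reads
\begin{equation*}
|\Psi(p,\omega_\gamma(p))|^2 \ll B^m \sum_{l=0}^m B^{-2l} \int_{\text{cap}} |\nabla_\omega^l \Psi(p,\omega)|^2 d\omega.
\end{equation*}
We sum over $\gamma$ and integrate over $p$. The derivatives in $\omega$ are controlled by the action of $\mathfrak{so}(n)$, so this gives \eqref{eq:sampling}.
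\end{proof}

For instance, if $u$ is a square-integrable eigenfunction, then taking $\Psi = u$ and $Y = 1/N$ recovers the well-known bound
\begin{equation}
\label{eq:Hecke}
\sum_{0 < |\xi| \leq N} |\rho_u(\xi)|^2 \ll_{u, \Gamma} N^m \qquad (N \geq 1).
\end{equation}

Next we recall the Kirillov model. For real $t$, the spherical principal series $\pi_t$ is the irreducible unitary representation of $G$ on $L^2(\mr^m)$ given by $\pi_t(g^{-1}) f(x) = |g'(x)|^{m/2+it} f(gx)$, where $|g'(x)|$ is the conformal factor. We transport it by the map
\begin{equation*}
f \longmapsto \kappa(\eta) = |\eta|^{m/2 - it} \int_{\mr^m} f(x) e^{i \eta \cdot x} dx
\end{equation*}
to the space $L^2(\mr^m, |\eta|^{-m} d\eta)$. There
\begin{equation}
\label{eq:Paction}
\pi_t(\bn(x) \ba(y)) \kappa(\eta) = e^{i \eta \cdot x} \kappa(y \eta),
\end{equation}
and $SO(m)$ acts by rotations, none of which involves $t$. In particular, the operators $E = \eta \cdot \nabla$ and $R_{ij} = \eta_i \partial_j - \eta_j \partial_i$ come from $\mathfrak g$. Every function in $C_c^\infty(\mr^m \setminus \{0\})$ is a smooth vector, since the corresponding $f$ is Schwartz.

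The Lie algebra $\mathfrak{so}(n)$ is spanned by $\mathfrak{so}(m)$ and by elements $X_1, \dots, X_m$, where $X_j$ acts on $f$ as $(|x|^2 - 1)\partial_j - 2x_j (x \cdot \nabla + \frac m2 + it)$. The Fourier transform turns this operator into $i[\eta_j \nabla^2 - 2(E + \frac m2 - it)\partial_j + \eta_j]$. After conjugation by $|\eta|^{m/2-it}$ it becomes
\begin{equation}
\label{eq:Xj}
\pi_t(X_j) = i \Big[ \eta_j \nabla^2 - 2 E \partial_j + \eta_j - \Big( \frac{m^2}{4} + t^2 \Big) \frac{\eta_j}{|\eta|^2} \Big].
\end{equation}
What matters is that $t$ occurs only in the last term, which is a multiplication operator. The spherical vector is
\begin{equation*}
W_t(\eta) = \frac{|\eta|^{m/2} K_{it}(|\eta|)}{|\Gamma(\frac m2 + it)|},
\end{equation*}
and the relation $\pi_t(X_j) W_t = 0$ is Bessel's equation. By \cite[6.576.4]{GR},
\begin{equation}
\label{eq:Ksquare}
\int_0^\infty r^{a} K_{it}(r)^2 \frac{dr}{r} = \frac{2^{a-3} \Gamma(\frac a2)^2}{\Gamma(a)} |\Gamma(\tfrac a2 + it)|^2 \qquad (a > 0).
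\end{equation}
The case $a = m$ shows that $\|W_t\|$ is independent of $t$, and we scale the measure so that $\|W_t\| = 1$.

\begin{lemma}
\label{lemma:isometry}
Let $\cF$ be a part of the spectrum on which $t_u$ is real and bounded. There is a $G$-equivariant isometry $(\kappa_u) \mapsto \Psi$ from $\int_\cF^{\oplus} \pi_{t_u} du$ into $L^2(\Gamma \backslash G)$ with the following property. If $(\kappa_u)$ is a smooth vector and $0 \neq \xi \in \Lambda^*$, then the coefficient of $e^{i \xi \cdot x}$ in $\Psi(\bn(x)\ba(y))$ is
\begin{equation}
\label{eq:coefficient}
|\xi|^{-m/2} \int_\cF \rho_u(\xi) \kappa_u(y \xi) du.
\end{equation}
\end{lemma}
\begin{proof}
For $b \in L^2(\cF)$ put $\Phi_b = \int_\cF b(u) u \, du$, viewed as a function on $\Gamma \backslash G$. The mean value property of eigenfunctions gives
\begin{equation*}
\langle \Phi_b(\, \cdot \, g), \Phi_{b'} \rangle = \int_\cF b(u) \overline{b'(u)} \langle \pi_{t_u}(g) W_{t_u}, W_{t_u} \rangle du.
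\end{equation*}
Thus $(b(u) \pi_{t_u}(g) W_{t_u}) \mapsto \Phi_b(\, \cdot \, g)$ extends to an isometry on the span $\mathcal V$ of these vectors, and $\mathcal V$ is dense because each $\pi_t$ is irreducible. For vectors in $\mathcal V$, formula \eqref{eq:coefficient} follows from \eqref{eq:Fourier}, \eqref{eq:Paction} and the Iwasawa decomposition. A dense $G$-invariant space of smooth vectors is dense in the smooth topology \cite{Poulsen}. Both the Fourier coefficient and \eqref{eq:coefficient} are continuous in that topology, by the Sobolev embedding and the fact that $u \mapsto \rho_u(\xi)$ lies in $L^2(\cF)$. So the formula holds for all smooth vectors.
\end{proof}

The following lemma supplies a single test vector for a whole window.
\begin{lemma}
\label{lemma:vector}
For each $T \geq 1$ there is a smooth radial function $\kappa$, supported on $|\eta| \asymp T$ and with $\|\kappa\| \asymp 1$, that has the following property. If $B \geq 1$ and $t$ is real with $|t^2 - T^2| \leq BT$, then in the representation $\pi_t$ we have $\|\kappa\|_l \ll_l B^l$ for all $l \geq 0$.
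\end{lemma}
We postpone its proof to Section \ref{section:vector}.

For the lower bounds we shall need one Bessel integral. Given $w \in C_c^\infty(0,\infty)$, $t \geq 1$ and $X > 0$, define
\begin{equation}
I_w(t,X) = \frac{t e^{\pi t/2}}{\pi} \int_0^\infty w(y) K_{it}(Xy) \frac{dy}{y}, \qquad
\alpha(t) = \frac{\pi e^{-\pi t/2}}{t |\Gamma(\frac m2 + it)|} \asymp t^{-\frac{m+1}{2}}.
\end{equation}
\begin{lemma}
\label{lemma:Bessel}
Let $\widetilde w(s) = \int_0^\infty w(y) y^{-s-1} dy$, and fix $\sigma > 0$. Then
\begin{equation}
\label{eq:IMellin}
I_w(t,X) = \frac{1}{2\pi i} \int_{(\sigma)} \widetilde w(s) H(t,s) \Big( \frac tX \Big)^s ds,
\end{equation}
where $H(t,s) \ll_\sigma (1+|s|)^{O_\sigma(1)}$ uniformly in $t \geq 1$. Moreover, $I_w(t,X) = w(t/X) + o(1)$ as $t \to \infty$, uniformly for $X \asymp t$.
\end{lemma}
\begin{proof}
The Mellin transform of $K_{it}$ gives \eqref{eq:IMellin} with
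\begin{equation*}
H(t,s) = \pi^{-1} 2^{s-2} t^{1-s} e^{\pi t/2} \Gamma\Big(\frac{s+it}{2}\Big) \Gamma\Big(\frac{s-it}{2}\Big).
\end{equation*}
Stirling's formula yields the stated bound, and shows that $H(t,s) \to 1$ for fixed $s$. The last assertion follows by dominated convergence and Mellin inversion.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}
\subsection{Short windows}
\begin{proposition}
\label{prop:short}
Let $T \geq 1$, and let $\cF$ consist of the $u$ with $t_u \geq 0$ and $|t_u^2 - T^2| \leq T + N/q$. Then $\cD_\cF(N) \ll v^{-1} (T + N/q)^m$.
\end{proposition}
\begin{proof}
Let $B = 1 + N/(qT)$, let $\kappa$ be given by Lemma \ref{lemma:vector}, and let $b \in L^2(\cF)$. Let $\Psi$ be the image of the smooth vector $(b(u) \kappa)$ under the isometry of Lemma \ref{lemma:isometry}. It is invariant under $SO(m)$ since $\kappa$ is radial, and Lemma \ref{lemma:vector} shows that $\|\Psi\|_l \ll B^l \|b\|$ for $l \leq m$. Because $\kappa$ does not depend on $u$, the coefficient \eqref{eq:coefficient} factors as
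\begin{equation*}
|\xi|^{-m/2} \kappa(y \xi) \int_\cF b(u) \rho_u(\xi) du.
\end{equation*}
Choose $Y \asymp T/N$ small enough that $\kappa(y\xi) = 0$ whenever $y \leq Y$ and $|\xi| \leq N$. For $0 < |\xi| \leq N$ we then have
\begin{equation*}
\int_Y^\infty |\xi|^{-m} |\kappa(y\xi)|^2 \frac{dy}{y^{m+1}} \asymp T^{-m}.
\end{equation*}
Also $1 + (qY)^{-1} \asymp B$. Parseval's formula in $x$ and Lemma \ref{lemma:sampling} now give
\begin{equation*}
v T^{-m} \sum_{0 < |\xi| \leq N} \Big| \int_\cF b(u) \rho_u(\xi) du \Big|^2 \ll B^m \|b\|^2.
\end{equation*}
Since $BT = T + N/q$, this is the dual form of the proposition.
\end{proof}

\subsection{General windows}
Define $U_0 = \max(1, T-\Delta)$ and $U_{j+1}^2 = U_j^2 + U_j + N/q$. Proposition \ref{prop:short}, with $U_j$ in place of $T$, applies to the interval $[U_j, U_{j+1}]$. If $U_0 = 1$, it also applies to $[0,1]$. We always have $U_{j+1} - U_j \geq 1/3$, and as long as $U_{j+1} \leq T$ we also have $U_{j+1} - U_j \geq N/(2qT)$. Therefore $[T-\Delta, T]$ is covered by
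\begin{equation*}
\ll 1 + \frac{T\Delta}{T + N/q}
\end{equation*}
of these intervals, all with $U_j \leq T$. Each contributes $O(v^{-1}(T+N/q)^m)$ to $\cD(T,\Delta,N)$, and Theorem \ref{thm:upper} follows.

\section{Bounds on the test vector}
\label{section:vector}
Here we prove Lemma \ref{lemma:vector}. By \eqref{eq:Ksquare} with $a = m \pm \frac12$, and Stirling's formula,
\begin{equation*}
\int_{\mr^m} \Big( \frac{|\eta|}{T} \Big)^{\pm 1/2} |W_T(\eta)|^2 \frac{d\eta}{|\eta|^m} \ll 1.
\end{equation*}
Thus at least half of the mass of $W_T$ lies in a region $|\eta| \asymp T$. We may therefore fix a radial function $\phi_0 \in C_c^\infty(\mr^m \setminus \{0\})$, independent of $T$, such that
\begin{equation*}
\kappa(\eta) = \phi_0(\eta/T) W_T(\eta)
\end{equation*}
has $\|\kappa\| \asymp 1$.

Call a function \emph{admissible} if it is a sum of boundedly many terms
\begin{equation}
\label{eq:admissible}
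\phi(\eta/T) \, T^{-k} \pi_T(Y_1 \cdots Y_k) W_T,
\end{equation}
where $k$ is bounded, the $Y_i$ belong to the basis of $\mathfrak g$, and $\phi$ lies in a bounded subset of $C_c^\infty(\mr^m \setminus \{0\})$. All these bounds are to be uniform in $T$, $t$ and $B$. Admissible functions have norm $O(1)$. Indeed, in the model of $\pi_T$ on $L^2(S^m)$ the spherical vector is constant, and each $Y_i$ acts as a smooth vector field plus $\frac m2 + iT$ times a smooth function.

Since $\kappa$ is admissible, it is enough to show that $B^{-1} \pi_t(Z)$ preserves admissibility for each $Z$ in the basis of $\mathfrak{so}(n)$. Write \eqref{eq:admissible} as $FV$, with $F(\eta) = \phi(\eta/T)$ and $V = T^{-k} \pi_T(Y_1 \cdots Y_k) W_T$. As $\pi_T(Z)$ annihilates $W_T$,
\begin{equation*}
\pi_T(Z) V = T^{-k} \sum_{i=1}^k \pi_T(Y_1 \cdots [Z,Y_i] \cdots Y_k) W_T,
\end{equation*}
and so $F \pi_T(Z) V$ is admissible. If $Z \in \mathfrak{so}(m)$, then $\pi_t(Z) = \pi_T(Z)$ is a combination of the $R_{ij}$, and the product rule finishes the matter.

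It remains to treat $Z = X_j$. From \eqref{eq:Xj} we obtain
\begin{multline}
\label{eq:Leibniz}
\pi_t(X_j)(FV) = F \pi_T(X_j) V - i (t^2 - T^2) \frac{\eta_j}{|\eta|^2} FV + i (\eta_j \nabla^2 F - 2 E \partial_j F) V \\
+ 2i \big( \eta_j \nabla F \cdot \nabla V - (EF) \partial_j V - (\partial_j F) EV \big).
\end{multline}
We have just dealt with the first term. The second is $(t^2 - T^2)/T$ times an admissible function, and this factor is at most $B$ in absolute value. The third is $T^{-1}$ times an admissible function. The second line of \eqref{eq:Leibniz} has the form $\sum_h \phi_h(\eta/T) \partial_h V$, with the $\phi_h$ in a bounded subset of $C_c^\infty(\mr^m \setminus \{0\})$. Into this we insert the identity
\begin{equation*}
\partial_h = |\eta|^{-2} \Big( \eta_h E + \sum_{i} \eta_i R_{ih} \Big).
\end{equation*}
Its coefficients are $T^{-1}$ times functions of $\eta/T$, while $E$ and $R_{ih}$ lie in $\pi_T(\mathfrak g)$. The second line is therefore a sum of terms \eqref{eq:admissible} with $k+1$ in place of $k$. This proves Lemma \ref{lemma:vector}, and completes the proof of Theorem \ref{thm:upper}.

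\section{Spectral summation in the cusp}
\label{section:cusp}
The rest of the paper is concerned with lower bounds. From now on $\Gamma$ is fixed, and implied constants may depend on it. We shall use a large parameter $A$, on which they do not depend unless this is indicated.

\subsection{The weight function}
Fix an even function $g \geq 0$, not identically zero, whose Fourier transform $\widehat g(r) = \int g(t) e^{itr} dt$ is smooth and supported in $[-1,1]$. In this section and the next, $T$ is large. Shortening the window if necessary, we assume that $1 \leq \Delta \leq T/2$. Put $T_1 = T - \Delta/2$ and
\begin{equation}
h(t) = \frac{t^2}{T^2} \sum_{\pm} g\Big( \frac{A(t \pm T_1)}{\Delta} \Big).
\end{equation}
Then $h$ is even, it is non-negative on $\mr$, and $\widehat h$ is supported in $[-A,A]$. On $[T-\Delta,T]$ we have $h \ll 1$, and
\begin{equation}
\label{eq:hmass}
\int_{T-\Delta}^T h(t) dt \gg \frac{\Delta}{A}.
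\end{equation}

\begin{lemma}
\label{lemma:tails}
Let $\nu$ be a positive measure on $[1,\infty)$ such that $\nu([U, U + \min(\Delta,U)]) \leq L (1 + U/T)$ for all $U \geq 1$. Then the integral of $h \, d\nu$ over the complement of $[T-\Delta,T]$ is $O(A^{-2} L)$.
\end{lemma}
\begin{proof}
Outside the window we have $|t - T_1| \geq \Delta/2$ and $h(t) \ll (t/T)^2 (A|t-T_1|/\Delta)^{-6}$. Cover $[1,\Delta]$ by dyadic intervals, over which the factor $(t/T)^2$ is summable, and cover $[\Delta,\infty)$ by intervals of length $\Delta$.
\end{proof}

\subsection{The summation formula}
Let $\mathcal S$ be a set of representatives for $\Gamma_\infty/\Lambda$ containing the identity, and let $R_\tau$ be the linear part of $\tau \in \mathcal S$. Write $\psi_{t,\xi}(x,y) = y^{m/2} K_{it}(|\xi| y) e^{i \xi \cdot x}$.
\begin{lemma}
\label{lemma:summation}
Let $\mu$ be a complex measure on $\mh$ with compact support contained in the region $y > e^{A/2}/q$. Then
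\begin{equation}
\label{eq:summation}
\int h(t_u) |\mu(u)|^2 du \gg \sum_{0 \neq \xi \in \Lambda^*} \int_0^\infty h(t) \Big| \sum_{\tau \in \mathcal S} \mu(\psi_{t,\xi} \circ \tau) \Big|^2 t \sinh(\pi t) dt.
\end{equation}
\end{lemma}
\begin{proof}
Let $k(p,p')$ be the point-pair invariant with Selberg transform $h$. It vanishes when the distance from $p$ to $p'$ exceeds $A$. By the pre-trace formula, the left side of \eqref{eq:summation} is the integral of $\sum_{\gamma \in \Gamma} k(p, \gamma p')$ against $d\mu(p) d\overline{\mu}(p')$. For $\gamma \notin \Gamma_\infty$, \eqref{eq:height} gives $y(p)/y(\gamma p') \geq q^2 y(p) y(p') > e^A$, so only $\Gamma_\infty$ contributes. We have
\begin{equation*}
\sum_{\gamma \in \Gamma_\infty} k(p, \gamma p') = \frac{1}{|\mathcal S|} \sum_{\tau, \tau' \in \mathcal S} k_\Lambda(\tau p, \tau' p'), \qquad k_\Lambda(p,p') = \sum_{\gamma \in \Lambda} k(p, \gamma p').
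\end{equation*}
Now expand $k_\Lambda$ in a Fourier series. By Kontorovich--Lebedev inversion, the term with frequency $\xi \neq 0$ is
\begin{equation*}
\frac{2}{\pi^2 \operatorname{vol}(\mr^m/\Lambda)} \int_0^\infty h(t) \psi_{t,\xi}(p) \overline{\psi_{t,\xi}(p')} \, t \sinh(\pi t) dt.
\end{equation*}
The term with $\xi = 0$ is a positive multiple of $\int_\mr h(t) y^{m/2+it} y'^{\,m/2-it} dt$. This kernel is positive semidefinite, so it may be dropped.
\end{proof}

\subsection{The diagonal}
Fix a non-zero $\xi_0 \in \Lambda^*$ that is not fixed by any $R_\tau \neq 1$.
\begin{proposition}
\label{prop:first}
If $T$ is sufficiently large and $N \geq |\xi_0|$, then $\cD(T,\Delta,N) \gg \Delta T^m$.
\end{proposition}
\begin{proof}
Take $w \in C_c^\infty(0,\infty)$ with $w = 1$ on $[\frac12,1]$, and a bounded fundamental domain $\Omega$ for $\Lambda$. Let
\begin{equation*}
\mu(u) = \frac{1}{\operatorname{vol}(\Omega)} \int_0^\infty \int_\Omega u(x,y) e^{-i \xi_0 \cdot x} y^{-m/2} w\Big( \frac{|\xi_0| y}{T} \Big) \frac{dx \, dy}{y}.
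\end{equation*}
For $t_u \geq 1$ this equals $\alpha(t_u) \rho_u(\xi_0) I_w(t_u,T)$. On the rest of the spectrum it is exponentially small in $T$.

Lemma \ref{lemma:summation} applies once $T$ is large in terms of $A$. Keep only the term $\xi = \xi_0$, to which only $\tau = 1$ contributes. By Lemma \ref{lemma:Bessel} and \eqref{eq:hmass},
\begin{equation*}
\int h(t_u) |\mu(u)|^2 du \gg \int_{T-\Delta}^T h(t) |I_w(t,T)|^2 \frac{dt}{t} \gg \frac{\Delta}{AT}.
\end{equation*}
On the other hand, \eqref{eq:IMellin} with $\sigma = 1$ gives $|\mu(u)|^2 \ll T^{-2} t_u^{1-m} |\rho_u(\xi_0)|^2$ for $t_u \geq 1$. By Theorem \ref{thm:upper}, the measure $|\mu(u)|^2 du$ therefore satisfies the hypothesis of Lemma \ref{lemma:tails} with $L \asymp \Delta/T$. Fixing $A$ large, we find that the window $[T-\Delta,T]$ has mass $\gg \Delta/T$ for this measure. Hence $\int_{T-\Delta \leq t_u \leq T} |\rho_u(\xi_0)|^2 du \gg \Delta T^m$.
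\end{proof}

\section{Periods over a hyperplane}
In this section $n \geq 3$, and our goal is
\begin{proposition}
\label{prop:middle}
There is a constant $C_0$ such that if $C_0 T \leq N \leq T\Delta/C_0$, then $\cD(T,\Delta,N) \gg \Delta T N^{m-1}$.
\end{proposition}

\subsection{Two expressions for the period}
Fix $\gamma_0 \in \Gamma \setminus \Gamma_\infty$, and let $x_0 = \gamma_0^{-1} \infty$ and $x_1 = \gamma_0 \infty$. The vertical hyperplane over $x_1 + \xi_0^\perp$ has both $x_1$ and $\infty$ on its boundary. Its preimage under $\gamma_0$ is therefore the vertical hyperplane over $x_0 + \Pi$, for some subspace $\Pi \subset \mr^m$ of codimension one. Fix non-negative functions $\beta \in C_c^\infty(\Pi)$ and $w \in C_c^\infty(0,\infty)$, neither identically zero, and let $\chi(x',y) = \beta(x') w(y) y^{m/2-1}$. For $C \geq 1$ define
\begin{equation}
\label{eq:Plow}
P(u) = \int_0^\infty \int_\Pi u(x_0 + x', y) \chi(Cx', Cy) \frac{dx' dy}{y^m}.
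\end{equation}
The measure here is the hyperbolic volume on the hyperplane. The element $\gamma_0$ conjugates the dilation by $1/C$ about $x_0$ into the dilation by $C$ about $x_1$. Since $u$ is invariant under $\gamma_0$, we also have
\begin{equation}
\label{eq:Phigh}
P(u) = \int_0^\infty \int_{\xi_0^\perp} u(x_1 + x', y) \chi^*(x'/C, y/C) \frac{dx' dy}{y^m},
\end{equation}
where $\chi^* \geq 0$ is smooth, compactly supported, not identically zero, and independent of $C$.

\subsection{The long expansion}
\begin{lemma}
\label{lemma:long}
Suppose that $U \geq 1$ and that $U \leq t_u \leq 2U$ on $\cF$. Then
\begin{equation}
\label{eq:long}
\Big( \int_\cF |P(u)|^2 du \Big)^{1/2} \ll 1 + U^{-m/2} \sum_{j \geq 0} 2^{-jm} \cD_\cF(2^j UC)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi'$ denote the projection of $\xi$ to $\Pi$, and let $\widehat\beta(\zeta) = \int_\Pi \beta(x') e^{i \zeta \cdot x'} dx'$. Inserting \eqref{eq:Fourier} into \eqref{eq:Plow}, we find
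\begin{equation}
\label{eq:Pexpansion}
P(u) = P(u_0) + C^{-m/2} \alpha(t_u) \sum_{\xi \neq 0} \rho_u(\xi) e^{i \xi \cdot x_0} \widehat\beta(\xi'/C) I_w(t_u, |\xi|/C).
\end{equation}
As $t_u$ is real, $u_0$ vanishes on the discrete part of $\cF$. For an Eisenstein series it is a combination of $y^{m/2 \pm it}$ with bounded coefficients, so $P(u_0) \ll 1/t$. This accounts for the term $1$ in \eqref{eq:long}.

Split the sum in \eqref{eq:Pexpansion} into the block $|\xi| \leq UC$, numbered $j=0$, and the blocks $2^{j-1} UC < |\xi| \leq 2^j UC$ with $j \geq 1$. Apply \eqref{eq:IMellin} with $\sigma = 1/4$ for $j=0$, and with $\sigma = m+1$ for $j \geq 1$. For each $s$, the factor $H(t_u,s) (t_u/U)^s \ll (1+|s|)^{O(1)}$ comes out of the sum over $\xi$. What remains is a linear form in the $\rho_u(\xi)$ with coefficients
\begin{equation*}
a_\xi(s) = e^{i \xi \cdot x_0} \widehat\beta(\xi'/C) (UC/|\xi|)^s,
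\end{equation*}
and these do not depend on $u$. Counting lattice points in tubes gives
\begin{equation*}
\sum_{0 < |\xi| \leq X} |\widehat\beta(\xi'/C)|^2 \ll X C^{m-1}.
\end{equation*}
By a dyadic decomposition, the sum of $|a_\xi(s)|^2$ over the $j$-th block is thus $O(2^{-2jm} U C^m)$. Now \eqref{eq:long} follows from Minkowski's inequality, the rapid decay of $\widetilde w$, and the bound $\alpha(t_u) \ll U^{-(m+1)/2}$.
\end{proof}

If $\cF$ is the window $[U, U+\delta]$ with $1 \leq \delta \leq U$, then Theorem \ref{thm:upper} gives
\begin{equation}
\label{eq:Dapriori}
\cD_\cF(2^j UC) \ll 2^{jm} U^m (\delta + C) C^{m-1},
\end{equation}
and consequently
\begin{equation}
\label{eq:Papriori}
\int_{U \leq t_u \leq U + \delta} |P(u)|^2 du \ll (\delta + C) C^{m-1}.
\end{equation}

\subsection{The short expansion}
\begin{lemma}
\label{lemma:shortside}
Suppose that $C \leq \Delta$, and that both $C$ and $T/C$ are sufficiently large. Then
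\begin{equation*}
\int_{T-\Delta \leq t_u \leq T} |P(u)|^2 du \gg \Delta C^{m-1}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\mu$ be the measure in \eqref{eq:Phigh}. It is supported on $y \asymp C$, so Lemma \ref{lemma:summation} applies when $C$ is large in terms of $A$. On the right side of \eqref{eq:summation} we keep only $t \in [T-\Delta,T]$ and $\xi = k\xi_0$ with $k \asymp T/C$. For $\tau \in \mathcal S$ put $\theta_\tau = \xi_0 \cdot \tau x_1$. A change of variables gives
\begin{equation*}
\mu(\psi_{t,k\xi_0} \circ \tau) = e^{ik\theta_\tau} C^{m/2} \int_0^\infty w_{\tau,k}(y) K_{it}(kC|\xi_0| y) \frac{dy}{y},
\end{equation*}
where
\begin{equation*}
w_{\tau,k}(y) = y^{1-m/2} \int_{\xi_0^\perp} \chi^*(x',y) \exp\big(ikC (R_\tau^{-1}\xi_0) \cdot x'\big) dx'.
\end{equation*}
Let $\mathcal S'$ be the set of $\tau$ with $R_\tau \xi_0 = \pm \xi_0$. For $\tau \in \mathcal S'$, the function $w_{\tau,k}$ is a fixed $w^* \geq 0$ that is not identically zero. For the other $\tau$, integration by parts shows that $w_{\tau,k}$ and all its derivatives are $O(1/T)$. Lemma \ref{lemma:Bessel} therefore implies
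\begin{equation*}
\sum_{\tau \in \mathcal S} \mu(\psi_{t,k\xi_0} \circ \tau) = \frac{\pi C^{m/2}}{t e^{\pi t/2}} \Big( w^*\Big( \frac{t}{kC|\xi_0|} \Big) \sum_{\tau \in \mathcal S'} e^{ik\theta_\tau} + o(1) \Big).
\end{equation*}
For each $t$ there is an interval of $k$, of length $\asymp T/C$, on which the value of $w^*$ is $\gg 1$. The $\theta_\tau$ are fixed and $\mathcal S'$ is non-empty, so the average of $|\sum_{\tau \in \mathcal S'} e^{ik\theta_\tau}|^2$ over any sufficiently long interval is at least $1/2$. Using \eqref{eq:hmass}, we deduce
\begin{equation}
\label{eq:smoothlower}
\int h(t_u) |P(u)|^2 du \gg \frac{C^m}{T} \cdot \frac TC \int_{T-\Delta}^T h(t) dt \gg \frac{\Delta C^{m-1}}{A}.
\end{equation}

It remains to remove the part of the spectrum outside the window. If $t_u$ is imaginary or $t_u \leq 1$, then $h(t_u) \ll_A T^{-2}$, and $u(x,y) \ll y^{m/2}$ for $y \geq 1$. By \eqref{eq:Phigh}, these $u$ contribute $O_A(C^m T^{-2})$. For $t_u \geq 1$, the bound \eqref{eq:Papriori} and the assumption $C \leq \Delta$ allow us to apply Lemma \ref{lemma:tails} with $L \asymp \Delta C^{m-1}$. Both contributions are small compared to \eqref{eq:smoothlower} if we first fix $A$ large and then take $T$ large.
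\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:middle}]
Let $C$ be as in Lemma \ref{lemma:shortside}, and apply Lemma \ref{lemma:long} to the window $[T-\Delta,T]$, with $U = T-\Delta \asymp T$. The term $1$ in \eqref{eq:long} is negligible for large $C$, so
\begin{equation*}
\sum_{j \geq 0} 2^{-jm} \cD(T,\Delta, 2^j UC)^{1/2} \gg (\Delta T^m C^{m-1})^{1/2}.
\end{equation*}
By \eqref{eq:Dapriori}, the terms with $j > J$ contribute $O(2^{-J/2} (\Delta T^m C^{m-1})^{1/2})$. Since $\cD$ is non-decreasing in its last argument, there is a constant $J$ such that
\begin{equation*}
\cD(T,\Delta,2^J TC) \gg \Delta T^m C^{m-1}.
\end{equation*}
Finally take $C = N/(2^J T)$, which satisfies the conditions of Lemma \ref{lemma:shortside} if $C_0$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
One term of \eqref{eq:main} is still unaccounted for. As there may be no cusp forms in the window, we obtain it from the continuous spectrum.
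\begin{proposition}
\label{prop:third}
If $N \geq T \geq 1$ and $N$ is sufficiently large, then $\cD(T,1,N) \gg N^m$.
\end{proposition}
\begin{proof}
Let $\mathcal E(p,s) = \sum_{\gamma \in \Gamma_\infty \backslash \Gamma} y(\gamma p)^s$. We use the following standard facts, for which see \cite{Langlands}, or \cite[Chapter 6]{IwaniecBook} when $n=2$. The series converges for $\operatorname{Re} s > m$ and continues to $\operatorname{Re} s \geq m/2$. Its only poles there are finitely many simple ones $s_j \in (m/2, m]$, and the residues are square-integrable eigenfunctions. By the Maass--Selberg relation, its $L^2$ norm on a fixed compact set is $O((\operatorname{Re} s - m/2)^{-1/2})$ when $m/2 < \operatorname{Re} s \leq m+1$ and $|\operatorname{Im} s| \geq 1$.

By \eqref{eq:height}, the coefficient of $e^{i \xi \cdot x}$ in $\mathcal E$, for $\xi \neq 0$, is
\begin{equation*}
\frac{2 \pi^{m/2} (|\xi|/2)^{s-m/2}}{\operatorname{vol}(\mr^m/\Lambda) \Gamma(s)} \, \mathcal Z(\xi,s) \, y^{m/2} K_{s-m/2}(|\xi| y), \qquad \mathcal Z(\xi,s) = \sum_{x_\gamma \bmod \Lambda} \frac{e^{-i\xi \cdot x_\gamma}}{c_\gamma^{2s}}.
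\end{equation*}
For large $|\operatorname{Im} s|$, the power series of the Bessel function shows that the $L^2$ norm of $K_{s-m/2}/\Gamma(s)$ on $[1,2]$ is $\gg |s|^{-m/2}$ in the above strip. Hence
\begin{equation*}
\mathcal Z(\xi,s) \ll_\xi |s|^{m/2} (\operatorname{Re} s - m/2)^{-1/2}
\end{equation*}
there, which justifies the contour shift below.

Put $T_1 = T - \frac12$. Fix $\gamma_0 \notin \Gamma_\infty$, and write $x_0 = x_{\gamma_0}$ and $c_0 = c_{\gamma_0}$. Fix also a smooth function $\phi \geq 0$, not identically zero, supported on $\frac12 \leq |\xi| \leq 1$. Let
\begin{equation*}
a_\xi = \phi(\xi/N) e^{i \xi \cdot x_0} |\xi|^{-iT_1}, \qquad S(t) = \sum_\xi a_\xi |\xi|^{it} \mathcal Z(\xi, \tfrac m2 + it).
\end{equation*}
Then $\sum |a_\xi|^2 \asymp N^m$, and $|S(t)|$ is a constant multiple of $|\sum a_\xi \rho_u(\xi)|$ for $u = \mathcal E(\cdot, \frac m2 + it)$. So it suffices to show that $\int_{T-1}^T |S(t)| dt \gg N^m$.

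With $g$ as in Section \ref{section:cusp}, consider
\begin{equation*}
\mathcal J = \int_{-\infty}^\infty g(A(t-T_1)) (c_0^2/N)^{i(t-T_1)} S(t) dt.
\end{equation*}
Move the contour so that $s = \frac m2 + it$ lies on the line $\operatorname{Re} s = m+1$. By \eqref{eq:Hecke} and Cauchy's inequality, the pole at $s_j$ contributes $O_A(N^{m - (s_j - m/2)})$. Integrating term by term on the new line, we obtain
\begin{equation*}
\mathcal J = \frac1A \sum_{x_\gamma \bmod \Lambda} c_\gamma^{-m-2iT_1} \sum_\xi \phi(\xi/N) e^{i \xi \cdot (x_0 - x_\gamma)} \, \widehat g\Big( \frac1A \log \frac{|\xi| c_0^2}{N c_\gamma^2} \Big) + o(N^m)
\end{equation*}
as $N \to \infty$ with $A$ fixed, uniformly in $T$. The support of $\widehat g$ leaves only $O_A(1)$ points $x_\gamma$. Those with $x_\gamma \not\equiv x_0 \pmod{\Lambda}$ contribute $O_A(1)$, by Poisson summation in $\xi$. Since $\widehat g(0) > 0$, the remaining term has absolute value $\gg N^m/A$ for large $A$. Thus $|\mathcal J| \gg N^m/A$ once $N$ is large in terms of $A$.

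On the other hand, Theorem \ref{thm:upper} and the assumption $T \leq N$ show that the integral of $|S(t)|$ over a unit interval at distance $d$ from $T_1$ is $O(N^m (1+d)^{m/2})$. For negative $t$ this uses the relation $\mathcal Z(\xi, \overline s) = \overline{\mathcal Z(-\xi, s)}$. The range $|t - T_1| \geq \frac12$ therefore contributes $O(A^{-2} N^m)$ to $\mathcal J$. Fixing $A$ large, we conclude that $\int_{T-1}^T |S(t)| dt \gg N^m$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. Since
\begin{equation*}
(T\Delta + N)(T+N)^{m-1} \asymp \Delta T^m + \Delta T N^{m-1} + N^m,
\end{equation*}
the upper bound is Theorem \ref{thm:upper}. For the lower bound, note that $\cD(T,\Delta,N) \geq \cD(T,1,N)$. If $T$ is bounded, then all three terms are $O(N^m)$, and Proposition \ref{prop:third} suffices provided $N_0$ is large enough.

Suppose then that $T$ is large. Proposition \ref{prop:first} gives $\cD(T,\Delta,N) \gg \Delta T^m$. This is $\gg N^m$ when $N \leq T$, and Proposition \ref{prop:third} gives $\cD(T,\Delta,N) \gg N^m$ when $N \geq T$. The middle term is $O(\Delta T^m)$ if $n=2$ or $N \leq C_0 T$, and it is $O(N^m)$ if $N \geq T\Delta/C_0$. In the one remaining range it is supplied by Proposition \ref{prop:middle}. \qed

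\end{document}
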